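\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{hyp}[prop]{Hypothesis}

\title{Quadratic growth and complex Bohr--Sommerfeld rules for the
magic parameters of twisted bilayer graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the chiral model of twisted bilayer graphene, with the
Bistritzer--MacDonald potential, has between $cR^2$ and $CR^2$ complex magic
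parameters of modulus at most $R$, for all large $R$. In a sector of fixed
opening around the real axis, we label these parameters by two quantum numbers,
find their multiplicities, and obtain a Weyl law with remainder $O(R)$. Its
density is not invariant under rotations.

The proof extends the equation to the complexified plane, where a
conjugation by exponentially large factors reduces it to a small perturbation
of a model problem.
\end{abstract}

\section{Introduction}

The eigenvalues of a self-adjoint semiclassical operator are counted by a
volume in phase space. Without self-adjointness, volumes usually give upper
bounds only. Lower bounds are much harder, because very accurate quasimodes
may exist far from any eigenvalue.

Analytic coefficients offer a way around this. Melin and Sj\"ostrand \cite{MS}
obtained two-dimensional lattices of eigenvalues from complex Lagrangian tori.
Deleporte and Le Floch \cite{DL} determined the spectrum of analytic
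Berezin--Toeplitz operators near regular energy levels, for a skew-adjoint part
which is small but independent of the semiclassical parameter. Here we carry
the strategy of \cite{DL} over to a counting problem from condensed matter
physics.

\subsection{The chiral model and its magic parameters}

Let $\omega=e^{2i\pi/3}$ and, for $(z,w)\in\C^2$,
\[
 a(z,w)=\sum_{k=0}^2\omega^ke^{z\bar\omega^k-w\omega^k},\qquad
 b(z,w)=-a(-z,-w),\qquad A=\begin{pmatrix}0&a\\b&0\end{pmatrix}.
\]
Let $\Lambda=\frac{2i\pi}3(\Z+\omega\Z)$, and let $\chi$ be the character of
$\Lambda$ such that $\chi(\frac{2i\pi}3\omega^k)=\bar\omega$. Then
$a(z+\gamma,w+\bar\gamma)=\chi(\gamma)a(z,w)$ for $\gamma\in\Lambda$. We study
\[
 P(\alpha)=\partial_{\bar z}-\alpha A(z,\bar z),\qquad\alpha\in\C,
\]
acting, with Sobolev domain, on
\[
 \mathcal H=\{u\in L^2_{\rm loc}(\C,\C^2):\
 u(z+\gamma)=\diag(\overline{\chi(\gamma)},\chi(\gamma))u(z)
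 \text{ for all }\gamma\in\Lambda\}.
\]
This is the chiral limit \cite{TKV} of the Bistritzer--MacDonald model
\cite{BM}, and $1/\alpha$ is proportional to the twisting angle. The operator
$D(\alpha)$ of \cite{BEWZ} becomes $-iP(\alpha)$, with the same $\alpha$, after
the dilation $z\mapsto2z$ and conjugation by $\diag(1,i)$.

A parameter $\alpha$ is \emph{magic} if the model has a flat band at energy
zero. This happens if and only if $P(\alpha)$ has a non-trivial kernel in
$\mathcal H$; see \cite{BEWZ,BHZ2}, or \cite[Theorem 2]{Z} at quasimomentum $0$.
We call the dimension of this kernel the \emph{multiplicity} of $\alpha$. The
map $u\mapsto\overline{u(\bar z)}$ shows that $\alpha$ and $\bar\alpha$ have the
same multiplicity.

\subsection{Distribution in the complex plane}

Becker, Embree, Wittsten and Zworski \cite{BEWZ} identified the magic parameters
with the reciprocals of the eigenvalues of a compact non-self-adjoint operator.
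They proved by a trace formula, later generalised in \cite{Zeng}, that the magic
set is not empty, and they left its description as an open problem; see also
the survey \cite{Z}. The first real magic parameter was located in
\cite{WL,BHZ1}, and double ones were found in \cite{BHZ3}. Becker, Humbert and
Zworski \cite{BHZ1} proved that the magic set is infinite. Their argument rests
on the transcendence of $\pi$ and gives no rate of growth. Heuristic WKB
descriptions for real $\alpha$ appear in \cite{RGMN} and, for a related scalar
model, in \cite{DZZ}.

We determine the order of growth of the magic set. Let $\mathcal N(R)$ be the
number of magic parameters with $|\alpha|\le R$, counted with multiplicity, and
let $\mathcal N_\theta(R)$ be the number of those which also satisfy
$|\arg\alpha|\le\theta$. The constant $\Theta>0$ below is defined in
\eqref{eq:Psi}.

\begin{theorem}\label{thm:count}
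There exist $c,C>0$ such that $cR^2\le\mathcal N(R)\le CR^2$ for all large $R$.

Moreover, there exist $\theta_0>0$ and a positive continuous function $d$ on
$(0,\theta_0]$, given by \eqref{eq:density}, such that for every
$\theta\in(0,\theta_0]$,
\[
 \mathcal N_\theta(R)=R^2\int_0^\theta d(\vartheta)\,\dd\vartheta+O(R).
\]
As $\vartheta\to0$, one has
$d(\vartheta)\sim3\Theta^2/(2\pi\log(1/\vartheta))$.
\end{theorem}

In particular, the arguments of the magic parameters are not equidistributed.
A count by the volume of the characteristic set in real phase space would
predict a rotation-invariant density, so that count is false for this
potential.

Theorem \ref{thm:count} follows from a quantization rule with two quantum
numbers. For $\kappa\in\frac12\Z$, put $\mu=\frac13$ if $\kappa\in\Z$ and
$\mu=\frac16$ otherwise, and let
\[
 G(\kappa)=\frac1{2\pi}\Gamma(\tfrac12+\mu+\kappa)\Gamma(\tfrac12-\mu+\kappa).
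\]
In Proposition \ref{prop:normal} we construct a function $J$, holomorphic near
$0$, with $J(0)=\Theta$. For $\kappa\ge0$ set
\begin{equation}\label{eq:B}
 B_\kappa(\alpha)=\alpha J(\kappa/\alpha)-2i\kappa\log\alpha+i\log G(\kappa).
\end{equation}
As $(1+\kappa)/\alpha\to0$, one has $B_\kappa'\to\Theta$ and, by Stirling's
formula, $B_\kappa(\alpha)\sim\Theta\alpha$. Thus, if $m,n\ge0$ are integers with
$n$ large and $m/n$ small, Rouch\'e's theorem shows that
\[
 B_{m/2}(\beta)=\pi\Big(n+\frac{m+1}2\Big)
\]
has a unique solution $\beta_{m,n}$ such that $|\Theta\beta_{m,n}-\pi n|\le n$.

\begin{theorem}\label{thm:BS}
There exist $c_0,n_0,\theta_1,R_0>0$ with the following properties.
\begin{enumerate}
\item For $n\ge n_0$ and $0\le m\le c_0n$, the discs
$\{|\alpha-\beta_{m,n}|<1/\Theta\}$ are disjoint, and each contains exactly one
magic parameter $\alpha_{m,n}$. Its multiplicity is $1$ if $m$ is even and $2$ if
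$m$ is odd.
\item One has $\alpha_{m,n}-\beta_{m,n}\to0$ as $n\to\infty$ and $m/n\to0$.
\item Every magic parameter with $|\alpha|\ge R_0$ and
$0\le\arg\alpha\le\theta_1$ is one of the $\alpha_{m,n}$.
\end{enumerate}
\end{theorem}

For fixed $m$, one has $\Im\alpha_{m,n}=\frac m\Theta\log n+O(1)$, and such a row
contributes only $O(R)$ parameters. The quadratic growth comes from the
uniformity of the rule up to $m$ proportional to $n$.

Our proof gives no value for $\theta_0$, and it does not decide whether
$\mathcal N(R)/R^2$ converges.

\subsection{Method of proof}

We take three ideas from \cite{DL}. One extends the data to a complexified phase
space. One then conjugates the problem to a model by operators which may be
exponentially large; the loss is beaten by exponentially small remainders if
the problem is close to a real one. Finally, one proves an a priori estimate,
since quasimodes do not produce eigenvalues. Here $|\alpha|^{-1}$ is the
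semiclassical parameter and $\arg\alpha$ measures the distance to the real
problem. The theorems of \cite{DL} do not apply to $P(\alpha)$, a system with two
degrees of freedom, and we do not use them.

In Section \ref{sec:ext} we turn $P(\alpha)u=0$ into a family of ordinary
differential equations in $w$, and then into a three-term relation between
Wronskians, in the manner of Sibuya \cite{S}. Sections \ref{sec:actions} and
\ref{sec:WKB} give the asymptotics of its coefficients. Section \ref{sec:local}
treats the stacking points, where the model is Whittaker's equation with an
index proportional to $|\alpha|$. Section \ref{sec:semi} contains the conjugation
and the a priori estimate, and the theorems are proved in Section
\ref{sec:global}.

We also borrow from the steepest descent method of Deift and Zhou \cite{DZ}.
Local models with a discrete index appear in \cite{BL}. At the lattice points we
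use positivity in place of an explicit model, as was done for Freud weights in
\cite{KM}.

\section{Holomorphic extensions}\label{sec:ext}

Consider the equation
\begin{equation}\label{eq:ode}
 \partial_wu=\alpha A(z,w)u .
\end{equation}
Its fundamental matrix $\Phi(z,w)$, normalised by $\Phi(z,0)=1$, is entire. If
$P(\alpha)u=0$ on an open set, then $\Phi(z,\bar z)^{-1}u(z)$ is holomorphic
there. Hence $u$ is the restriction to $w=\bar z$ of a unique holomorphic
solution of \eqref{eq:ode} defined for all $w$, which we still call $u$. The
Wronskian $[u,v]=u_1v_2-u_2v_1$ of two solutions depends on $z$ only.

We fix the notation
\[
 \varpi=e^{i\pi/3},\qquad\rho=\frac{2\pi}{3\sqrt3}<1.21,\qquad
 \lambda=\frac{2\pi}3e^{i\pi/6}\in\Lambda,\qquad
 rz=\rho+\omega(z-\rho)=\omega z+\bar\lambda,
\]
and $\bar rw=\rho+\bar\omega(w-\rho)$. The rotation $r$ about the stacking point
$\rho$ maps $0$ to $\bar\lambda$ and $\bar\lambda$ to $\lambda$, and
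$\varpi\, rz=\lambda-z$. One has
\begin{equation}\label{eq:sym}
 (a,b)(\varpi z,\bar\varpi w)=(\varpi b,\varpi a)(z,w),\qquad
 (a,b)(rz,\bar rw)=(a,\omega^2b)(z,w).
\end{equation}
Therefore $ab\,\dd w^2$ is invariant under both maps, and \eqref{eq:ode} is
preserved by
\[
 \mathcal Ru(z,w)=-(u_2,u_1)(\varpi z,\bar\varpi w),\qquad
 \mathcal Tu(z,w)=\diag(\bar\omega,\omega)\,u(rz,\bar rw).
\]
Split $\mathcal H$ into the spaces
$\mathcal H_j=\ker(\mathcal R-\varpi^j)$, $j\in\Z/6\Z$. On $\mathcal H_j$ one has
$\mathcal T=\omega^j$. Throughout, $\ell\in\{0,1,2\}$ is the residue of $j$ modulo
$3$, and $\varepsilon_j=\varpi^{j-\ell}=\pm1$.

\begin{lem}\label{lem:fred}
The operator $P(\alpha):\mathcal H_j\to\mathcal H_{j+1}$ is Fredholm of index
$0$, and its inverse is meromorphic in $\alpha$. Its kernels in $\mathcal H_j$
and $\mathcal H_{2-j}$ have the same dimension.
\end{lem}
\begin{proof}
Since $\chi\ne1$, the operator $P(0)$ has a compact inverse, and analytic
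Fredholm theory applies. The bilinear form $\int_{\C/\Lambda}[u,v]$ puts
$\mathcal H_{j+1}$ in duality with $\mathcal H_{2-j}$, and the transpose of
$P(\alpha)$ for this form is $-P(\alpha)$. So the cokernel in $\mathcal H_{j+1}$
is dual to the kernel in $\mathcal H_{2-j}$.
\end{proof}

Let $y_0$ be the solution of \eqref{eq:ode} with $y_0(z,0)=(1,1)$, and let
$y_k=\mathcal T^ky_0$ for $k\in\Z/3\Z$. Then
$y_1(z,\bar\lambda)=(\bar\omega,\omega)$, $y_2(z,\lambda)=(\omega,\bar\omega)$
and $\mathcal Ry_1=-y_2$. To a solution $u$ we associate
\[
 f(z)=[u,y_0](z)=u_1(z,0)-u_2(z,0).
\]
If $\mathcal Ru=\varpi^ju$, then $f(\varpi z)=\varpi^jf(z)$. If
$\mathcal Tu=\omega^ju$, then $[u,y_k](z)=\omega^{-jk}f(r^kz)$, and the Pl\"ucker
identity gives
\begin{equation}\label{eq:three}
 \sum_{k=0}^2\omega^{-jk}\,[y_{k+1},y_{k+2}](z)\,f(r^kz)=0.
\end{equation}
Conversely, let $f$ satisfy \eqref{eq:three} on an $r$-invariant open set where
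$[y_0,y_1]\neq0$. Then the three equations $[u,y_k]=\omega^{-jk}f\circ r^k$ have
a unique solution $u$, and $\mathcal Tu=\omega^ju$.

\section{Complex actions}\label{sec:actions}

\subsection{Turning points}

Let $e_i(v)=\sum_{n\ge0}v^{3n+i}/(3n+i)!$ for $i=0,1,2$. Expanding the
exponentials,
\begin{equation}\label{eq:add}
 \tfrac13a(z,w)=e_1(z)e_0(-w)+e_2(z)e_1(-w)+e_0(z)e_2(-w).
\end{equation}
For $|z|\le2\pi/3$ one has $|e_1(z)/z-1|<\frac12$. On this disc, $ab(z,0)$
therefore vanishes only at $z=0$, and
\[
 \mathfrak a(z)=\tfrac12\big((a/b)^{1/4}+(b/a)^{1/4}\big)(z,0)
\]
is holomorphic and non-vanishing. It satisfies $\mathfrak a(0)=1$ and
$\mathfrak a(\varpi z)=\mathfrak a(z)$.

\begin{lem}\label{lem:turn}
For $z\notin\Lambda$, the zeros of $ab(z,\cdot)$ are simple. They continue
holomorphically along every path in $\C\setminus\Lambda$, with uniformly bounded
speed. A zero $w(z)$ of $a$ satisfies $w''=1+w'^3$. If $w(z)$ is a zero of $b$
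and $k=w'(z)$, then $k'=-(1+k^3)$ and
\begin{equation}\label{eq:AB}
 ab(z,w(z)+v)=-\frac{9v}{1+k^3}\mathsf A(v)\mathsf B(v),\qquad
 \begin{cases}\mathsf A(v)=e_0(-v)-ke_1(-v)+k^2e_2(-v),\\
 \mathsf B(v)=(e_1(v)+ke_2(v))/v,\end{cases}
\end{equation}
where $\mathsf A$ is proportional to $a$.
\end{lem}
\begin{proof}
Let $Y_n=e^{w\omega^n-z\bar\omega^n}$, so that $b=-\sum\omega^nY_n$ and
$a=\sum\omega^n/Y_n$. The map $(z,w)\mapsto[Y_0:Y_1:Y_2]$ is a covering
homomorphism onto $(\C^*)^3/\C^*$, with kernel
$\{(\gamma,\bar\gamma):\gamma\in\Lambda\}$. If $b=0$ and $z\notin\Lambda$, it
follows that $Y_n=c(\omega^n+k)$ with $c\ne0$ and $k^3\ne-1$, and that $k$ is
bounded when $z$ stays away from $\Lambda$. Since
\[
 \frac{\omega^n}{\omega^n+k}=\frac{1-k\omega^{2n}+k^2\omega^n}{1+k^3},
\]
we obtain \eqref{eq:AB}, and the zero is simple. The sums
$\Sigma_i=\sum_n\omega^{in}Y_n$ satisfy $\partial_z\Sigma_i=-\Sigma_{i-1}$ and
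$\partial_w\Sigma_i=\Sigma_{i+1}$. Differentiating $\Sigma_1=0$ and
$k=\Sigma_0/\Sigma_2$ gives $w'=k$ and $k'=-(1+k^3)$. The map
$(z,w)\mapsto(-z,-w)$ exchanges the zeros of $a$ and of $b$.
\end{proof}

At $z=w=\rho$ one has $Y_n=\omega^n$, hence $k=0$ and
$ab(\rho,\rho+v)=-9e_0(-v)e_1(v)$. The only zero with $|v|\le\rho$ is $v=0$. For
$x\in(0,\rho]$, the real zeros of $ab(x,\cdot)$ are simple and never cross $0$.
So the first positive one, which we call $w(x)$ from now on, is a zero of $b$,
is analytic in $x$, and satisfies $w(\rho)=\rho$.

\begin{defn}
Let $\mathcal D=\{0<|z|<2\pi/3,\ |\arg z|<\pi\}$. The \emph{action} $\sigma$ is
the holomorphic extension to $\mathcal D$ of
\[
 \sigma(x)=\int_0^{w(x)}\sqrt{ab(x,w)}\,\dd w>0,\qquad0<x\le\rho .
\]
We set $\Omega(z)=\sigma(\bar\varpi z)-\sigma(z)$ and, for $0<x\le\rho$,
$p(x)=-\Re\Omega(x)=\Re\Omega(\varpi x)$.
\end{defn}

The extension exists. Indeed, along a path in $\mathcal D$ the zeros of
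$ab(z,\cdot)$ meet neither each other nor $0$, and they have bounded speed.
Their motion thus extends to an isotopy of the plane fixing $0$, which carries
the contour of integration.

By \eqref{eq:add}, $z^{-2}ab(z,\sqrt{2z}\,v)$ is holomorphic in $(\sqrt z,v)$ and
equals $9(1-v^4)$ at $z=0$. Hence $w$ and $\sigma$ are convergent series in
$\sqrt z$ near $0$. One has $w(z)\sim\sqrt{2z}$, and $\sigma(z)$ is asymptotic to
a positive multiple of $z^{3/2}$.

\subsection{A sign condition}

\begin{prop}\label{prop:sign}
One has $p>0$ on $(0,\rho)$, and $\Re\Omega=0$ on the segment
$[\rho,\varpi\rho]$.
\end{prop}
\begin{proof}
Let $w^*(x)$ be the zero of $a(x,\cdot)$ which is asymptotic to $i\sqrt{2x}$ as
$x\to0$, continued along $(0,\rho]$. Put $v=w^*-w$ and $k=w'$. By
\eqref{eq:sym} and the scaling above, for small $x$,
\begin{equation}\label{eq:period}
 \sigma(\varpi x)-\sigma(x)=\int_{[w,w^*]}\sqrt{ab}\,\dd w
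 =\frac{\pm3i}{\sqrt{1+k^3}}\int_0^1\sqrt{t\,v^3\mathsf A(tv)\mathsf B(tv)}\,\dd t .
\end{equation}

We first locate $v$. Since $k(\rho)=0$ and $k'=-(1+k^3)$, one has $k>0$ and
$(k^{-2})'\ge2$ on $(0,\rho)$. Thus $k\le(2x)^{-1/2}$, $kw\le1$ and $w\le\rho$.
Write $(w^*)'=\xi_1+i\xi_2$. By Lemma \ref{lem:turn},
$\xi_2'=(3\xi_1^2-\xi_2^2)\xi_2$, so $\xi_2>0$, and
\[
 (\xi_2^{-2})'\le2,\qquad(\xi_1/\xi_2^3)'=(1-8\xi_1^3)/\xi_2^3 .
\]
Both $\xi_2^{-2}$ and $\xi_1/\xi_2^3$ tend to $0$ at $x=0$. It follows that
$\xi_2\ge(2x)^{-1/2}\geq k$ and $\xi_1>0$. Hence $\Im v$ is positive and
increasing, $\Re v>-w$, and $\Re v+\Im v>0$.

For $x<\rho$, the argument of $v$ cannot equal $2\pi/3$. Indeed, if $t>0$ and
$\mathsf A(t\omega)=0$, then $e_0(-t)=-ke_1(-t)=k^2e_2(-t)$. This contradicts the
identity $(e_1^2-e_0e_2)(-t)=e_2(t)>0$. As $\arg v\to3\pi/4$ when $x\to0$, we
obtain
\begin{equation}\label{eq:v}
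 2\pi/3<\arg v<3\pi/4,\qquad\Re(kv)>-1,\qquad|kv|\le2,\qquad|v|\le2\rho .
\end{equation}
At $x=\rho$, one has $e_0(-v)=0$ and $|v|^3<14.2$. As a function of $v^3$,
$e_0(-v)$ has exactly one zero in this disc, by Rouch\'e's theorem and comparison
with $1-v^3/6$. A change of sign places this zero in $(6,6.4)$. So
$v(\rho)\in\omega\R_{>0}$ and $\Im v(\rho)<1.61$. Together with
$|\Re v|\le\rho$, this gives $|v|^3<8.2$ on all of $(0,\rho]$.

Now let $x<\rho$ and $0<t<1$, and put $\zeta=v^3$, so that $0<\arg\zeta<\pi/4$.
Subtracting $t\mathsf A(v)=0$ from the series of $\mathsf A(tv)$,
\[
 \mathsf A(tv)=1-t-\frac{t-t^2}2(kv)^2S_2+\frac{t-t^3}6\zeta S_3
 +\frac{t-t^4}{24}kv\,\zeta S_4 .
\]
Each $S_i$ is a series $1-d_1\zeta+d_2\zeta^2-\cdots$ with positive $d_n$. The
ratios of its consecutive coefficients are
\[
 \frac{n!}{(n+3)!}\,\frac{t-t^{n+3}}{t-t^n}\le\frac1{(n^2-1)(n+3)},
 \qquad n=i,\,i+3,\dots
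\]
Thus $|S_2-1|<0.6$. As $-(kv)^2$ has argument in $(\pi/3,\pi/2)$, the $S_2$ term
has positive imaginary part. For $i=3,4$ the ratios are at most $1/48$, and the
inequality $|\Im\zeta^n|\le n|\zeta|^{n-1}\Im\zeta$ gives
$\Im S_i<0<\Im(\zeta S_i)$. So $0<\arg(\zeta S_i)<\pi/4$, and the last two terms
also have positive imaginary part. We conclude that
$0<\arg\mathsf A(tv)<\pi$.

Next, $\mathsf B(tv)=B_1+\frac12tkvB_2$, where $B_1=e_1(tv)/(tv)$ and
$B_2=2e_2(tv)/(tv)^2$. The series give $\Re B_1\ge1$, $\Im B_1>0$ and
$|B_2-1|<0.15$. By \eqref{eq:v}, $0<\arg\mathsf B(tv)<\pi/2$.

The radicand in \eqref{eq:period} therefore has argument in $(0,7\pi/4)$ for
$x<\rho$, and it is positive for $x=\rho$. In particular no zero of $ab$ meets
the open segment $(w,w^*)$, and \eqref{eq:period} holds in a complex
neighbourhood of $(0,\rho]$. For $0<x<\rho$ the last integral is not real, so
$p(x)\ne0$. Since $p\sim\sigma$ at $0$, we get $p>0$.

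Finally, by \eqref{eq:sym}, $ab\,\dd w^2$ is real for $z\in\rho+\bar\omega\R$ and
$w\in\rho+\omega\R$. For such $z$ close to $\rho$, the simple zeros $w(z)$ and
$w^*(z)$ stay on the line $\rho+\omega\R$, and $ab\,\dd w^2<0$ between them. So
$\sigma(\varpi z)-\sigma(z)$ is imaginary. Its conjugate is $\Omega(\bar z)$, and
the last claim follows by analyticity.
\end{proof}

\subsection{The phase function}

Let $T$ be the open triangle with vertices $0,\rho,\varpi\rho$, and let $\Diamond$
be the open rhombus with vertices $0,\rho,\lambda,\varpi\rho$. Let $\tau$ be the
conformal map from $T$ to the lower half-plane which sends $0,\rho,\varpi\rho$ to
$\infty,1,-1$. Schwarz reflection extends it to an elliptic function such that
\[
 \tau(\omega z)=\tau(rz)=\tau(z),\qquad\tau(\varpi z)=\tau(\lambda-z)=-\tau(z).
\]
It has a triple pole at $0$, and $\tau-1$ has a triple zero at $\rho$. It
identifies $\Diamond$ with $\C\setminus((-\infty,-1]\cup[1,\infty))$.

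Let $c_1>0$ be such that $\sigma\sim c_1\tau^{-1/2}$ at $z=0$. Regarding $p$ as a
function of $\tau(x)\in[1,\infty)$, we define
\begin{equation}\label{eq:Psi}
 \Psi(\tau)=\frac1{i\pi}\int_1^\infty\frac{p(\tau')\,\dd\tau'}{\tau'+\tau},
 \qquad\Theta=2i\Psi(1)>0 .
\end{equation}

\begin{prop}\label{prop:Psi}
The function $\Psi$ is holomorphic on $\C\setminus(-\infty,-1]$. Its real part
has the sign of $-\Im\tau$, and $\Psi'(1)\in i\R_{>0}$. On $\Diamond$,
\begin{equation}\label{eq:split}
 \Psi(\tau)+\Psi(-\tau)=\Omega .
\end{equation}
Moreover $\Psi(\tau)\sim-ic_1\tau^{-1/2}$ as $\tau\to\infty$, uniformly for
$|\arg\tau|<\pi$.
\end{prop}
\begin{proof}
The first claims follow from $p>0$. Since $p\sim c_1\tau^{-1/2}$, the asymptotic
formula holds for $|\arg\tau|\le3\pi/4$. On the lower half-plane, the real parts
of both sides of \eqref{eq:split} are bounded and harmonic. By Proposition
\ref{prop:sign}, both have boundary values $p(|\tau|)$, $0$ and $-p(\tau)$ on
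$(-\infty,-1)$, $[-1,1]$ and $(1,\infty)$ respectively. Both sides tend to $0$ at
$-i\infty$, so they agree on $T$, hence on $\Diamond$. The asymptotic formula
for the other arguments follows from \eqref{eq:split} on $T$ and from
$\Psi(\bar\tau)=-\overline{\Psi(\tau)}$.
\end{proof}

\section{WKB states}\label{sec:WKB}

The sides of the triangle $0,\bar\lambda,\lambda$ in the $w$-plane are paths
along which WKB approximations are valid. This is a consequence of the
following inequalities.

\begin{lem}\label{lem:cone}
Let $0\le x\le\rho$ and $(x,w)\ne(0,0)$. If $w\in[0,\bar\lambda]$, then
$\Re a(x,w)>0$ and $\Re(\bar\varpi b(x,w))>0$. If $w\in[\bar\lambda,\lambda]$,
then $\Re a(x,w)>0>\Re b(x,w)$.
\end{lem}
\begin{proof}
Let $w=te^{-i\pi/6}$ with $0\le t\le2\pi/3$. Then $w^3=-it^3$, $t^3<9.2$ and
$x^3<1.77$. Truncating alternating series gives
\begin{align*}
 \Re e_0(-w)&\ge0.88,&\Re e_1(-w)&\ge-1.06\,t,&\Re e_2(-w)&\ge t^2/4,\\
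 \Re\bar\varpi e_0(w)&\ge0.44-0.145\,t^3,&-\Re\bar\varpi e_1(w)&\ge0.041\,t^4,&
 -\Re\bar\varpi e_2(w)&\ge t^2/4 .
\end{align*}
Also $e_0(x)\ge1$, $e_1(x)\ge x$ and $0\le e_2(x)\le0.515x^2$, while
$e_0(-x)\ge0.7$, $0.92x\le-e_1(-x)\le x$ and $e_2(-x)\ge0.48x^2$. By
\eqref{eq:add} and the arithmetic-geometric inequality,
\begin{align*}
 \tfrac13\Re a&\ge0.88x-0.55x^2t+t^2/4\ge x(0.88-0.31x^3),\\
 \tfrac13\Re(\bar\varpi b)&\ge0.4x-0.145xt^3+0.0196x^2t^4+0.175t^2
 \ge x(0.4-0.028t^3).
\end{align*}
The right-hand sides are positive for $x>0$. For $x=0$ the middle expressions
are positive.

Now let $w=\pi/\sqrt3+it$ with $|t|\le\pi/3$. Put
$\vartheta=\frac{\sqrt3}2(\rho-x)\in[0,\pi/3]$, $t'=\frac{\sqrt3}2t$ and
$h=\pi/\sqrt3-x$. Then
\[
 a=e^{-h-it}+2e^{(h+it)/2}\cos(\tfrac\pi6-\vartheta+it'),\qquad
 -b=e^{h+it}+2e^{-(h+it)/2}\sin(it'-\vartheta).
\]
Both terms of $a$ have argument at most $\pi/3$ in modulus. Since
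$\sinh t'\sin(t/2)\ge0$ and $\cosh t'<1.45$, one has
$-\Re b\ge\frac12e^h-2.9\,\vartheta e^{-h/2}$. This is positive, because
$e^{3h/2}\ge2e^{\sqrt3\vartheta}>5.8\,\vartheta$.
\end{proof}

Let $N=\mathfrak a\,e^{\alpha\sigma}$ on $\mathcal D$. For $\epsilon_0>0$ small,
let $V=\{0<|z|\le\rho+\epsilon_0,\ |\arg z|\le\epsilon_0\}$, so that
$r^kV\subset\mathcal D$ for all $k$.

\begin{prop}\label{prop:WKB}
If $\epsilon_0$ is small enough, then for $z\in V$, $|\arg\alpha|\le\epsilon_0$
and $|\alpha|$ large,
\begin{equation}\label{eq:nu}
 [y_{k+1},y_{k+2}](z)=2i\,\nu_k(z)N(r^{k+1}z)N(r^{k+2}z),\qquad
 \log\nu_k=O\big(\min(1,|\alpha|^{-1}|z|^{-3/2})\big).
\end{equation}
For real $z\in V$ one has $\arg(\nu_0/(\nu_1\nu_2))=O(|\arg\alpha|+|\alpha|^{-1})$.

For $k=2$, \eqref{eq:nu} also holds for all small $z\in\overline T\setminus\{0\}$.
There, $y_1(z,0)$ is proportional to
$(\mathfrak m-\frac12,\mathfrak m+\frac12)$ for a uniformly bounded holomorphic
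function $\mathfrak m(z)$.
\end{prop}
\begin{proof}
One has $[y_1,y_2](z)=[y_0,y_1](rz)$, and complex conjugation gives
$\nu_1(z,\alpha)=\overline{\nu_2(\bar z,\bar\alpha)}$. So it is enough to study
$[y_0,y_1](z)$ for $z\in V\cup rV$ and for small $z\in\overline T$.

Put $w=te^{-i\pi/6}$, $0\le t\le2\pi/3$, and multiply second components by
$e^{-i\pi/6}$. Then \eqref{eq:ode} becomes
\[
 u_1'=\alpha au_2,\qquad u_2'=\alpha\bar\varpi b\,u_1 .
\]
By Lemma \ref{lem:cone} and \eqref{eq:sym}, $a$ and $\bar\varpi b$ stay in a
compact subset of the open right half-plane, unless $(z,t)$ is close to
$(0,0)$. There, they equal $3z+\frac32\bar\varpi t^2$ and
$3\bar\varpi z+\frac32\varpi t^2$ up to $o(|z|+t^2)$. Thus, for $\epsilon_0$
small, both have argument at most $\pi/2-2\epsilon_0$ in modulus, and both have
size comparable to $|z|+t^2$.

Let $\xi=(\bar\varpi ab)^{1/2}$, $\gamma=(\varpi a/b)^{1/4}$ and
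$\beta=\gamma'/\gamma$, with principal branches. Taylor's formula gives
$a\partial_wb-b\partial_wa=O(|z|t+|z|^2+t^4)$. Therefore
\begin{equation}\label{eq:beta}
 |\beta|\le C+\frac{C|z|t}{(|z|+t^2)^2},\qquad\int|\beta|\,\dd t\le C,\qquad
 |\beta|\le C|z|^{-3/2}|\xi| .
\end{equation}

The quantity $\Re(u_1\bar u_2)$ increases along every non-zero solution. It is
positive for $y_0$ at $t=0$, hence everywhere. It is negative for $y_1$ at the
endpoint, hence at $t=0$. The latter fact shows that $\mathfrak m$ is bounded.

Write $y_0=c_+(\gamma,\gamma^{-1})+c_-(\gamma,-\gamma^{-1})$. The ratio
\[
 h=\frac{c_-}{c_+}=\frac{1-\gamma^2u_2/u_1}{1+\gamma^2u_2/u_1}
\]
is bounded, because $|\arg(\gamma^2u_2/u_1)|\le\pi-2\epsilon_0$. It satisfies
\[
 h'=-2\alpha\xi h-\beta(1-h^2),\qquad(\log c_+)'=\alpha\xi-\beta h .
\]
Hence $|h|'\le-c|\alpha\xi h|+C|\beta|$, and $|\alpha|\int|\xi h|\le C$. By
\eqref{eq:beta}, $\int|\beta h|\le C\min(1,|\alpha|^{-1}|z|^{-3/2})$. On the
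second half of the segment, $\beta$ and $1/\xi$ are bounded, so that
$h=O(|\alpha|^{-1})$ at the endpoint. The values of $\gamma$ at the two ends are
$e^{i\pi/12}(a/b)^{1/4}(z,0)$ and $e^{-i\pi/12}(a/b)^{1/4}(rz,0)$. Evaluating the
Wronskian at the endpoint, we find
\[
 [y_0,y_1](z)=2i\,\mathfrak a(z)\mathfrak a(rz)
 \exp\Big(\alpha\int\xi-\int\beta h+O(|\alpha|^{-1})\Big).
\]

For $z$ near $\rho$, deform $[0,\bar\lambda]$ into the broken line through the
turning point $w(z)$. This gives $\int\xi=\pm\sigma(z)\pm\sigma(rz)$, and both
signs are $+$ because $\Re\int\xi>0$ at $z=\rho$. The identity extends by
analyticity, which proves \eqref{eq:nu}.

The proof also gives $\log\nu_0=O(|\alpha|^{-1})$, since $rV$ stays away from $0$.
The function $\log\nu_2$ is bounded and holomorphic for $\alpha$ in a sector. By
Cauchy's estimate, $\log\nu_2(z,\alpha)-\log\nu_2(z,\bar\alpha)=O(|\arg\alpha|)$.
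For real $z$, the imaginary part of this difference is $\arg(\nu_1\nu_2)$.
\end{proof}

Relation \eqref{eq:three} now reads
\begin{equation}\label{eq:three2}
 \sum_{k=0}^2\omega^{-jk}\nu_k(z)\,(f/N)(r^kz)=0,\qquad z\in V .
\end{equation}

\section{Local model}\label{sec:local}

Let $X_0=2(\Psi(1)-\Psi)$. Fix $\delta>0$ so small that $X_0$ is univalent on
$\{|\tau-1|\le3\delta\}$, with $\Re\frac{X_0}{i(1-\tau)}>0$ there. We also require
that the component $\mathcal U$ of $\{|\tau(z)-1|<2\delta\}$ containing $\rho$
lies in $V$.

On $\mathcal U$ one has $\nu_k=\nu_0\circ r^k$. With $g=\nu_0f/N$, relation
\eqref{eq:three2} takes the exact form
\begin{equation}\label{eq:model}
 g(z)+\omega^{-j}g(rz)+\omega^{-2j}g(r^2z)=0 .
\end{equation}

\subsection{Normal form}

Let $\phi$ be the holomorphic function near $0$ such that $\phi(0)=0$ and
\[
 \mathcal C(x,\kappa)=-\frac x2+\kappa\log x+\kappa\phi(\kappa/x)
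\]
satisfies $\partial_x\mathcal C=-\frac12\sqrt{1-4\kappa/x}$. This is the phase of
Whittaker's equation. The next proposition deforms $\Psi$ so that it has this
form near $\tau=1$. The correction is odd in $\tau$, so \eqref{eq:split} is
preserved.

\begin{prop}\label{prop:normal}
For $s\in\C$ small, there exist a number $J(s)$, a bounded holomorphic function
$X_s$ on $\{|\tau-1|<2\delta\}$ with $X_s(1)=0$, and a bounded holomorphic function
$H_s$ on $\{|\tau-1|>\delta/4\}$ with $H_s(\infty)=0$, such that on the common
annulus
\begin{equation}\label{eq:normal}
 \Psi(\tau)+H_s(\tau)-H_s(-\tau)+\frac{X_s}2+\frac{iJ(s)}2
 =s\log\frac{(1+\tau)X_s}{i(1-\tau)}+s\,\phi\Big(\frac s{X_s}\Big).
\end{equation}
They depend holomorphically on $s$, and equal $\Theta$, $X_0$ and $0$ at $s=0$.
\end{prop}
\begin{proof}
The equation holds at $s=0$. Its linearisation there is
\[
 (J,X,H)\mapsto H(\tau)-H(-\tau)+X/2+iJ/2 .
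\]
This is an isomorphism onto the bounded holomorphic functions on the annulus.
Indeed, $H(-\tau)$ is holomorphic in the disc, so the negative part of the
Laurent series determines $H$, and the rest determines $J$ and $X$. The
holomorphic implicit function theorem applies.
\end{proof}

\subsection{Local solutions}

From now on, $\kappa\ge-\frac12$ satisfies $2\kappa\equiv\ell-1$ modulo $2$. Thus
$\mu=\frac13$ if $\ell=1$ and $\mu=\frac16$ otherwise. Let
$W_\kappa=W_{\kappa,\mu}$ be Whittaker's function, that is, the solution of
\[
 W''=\Big(\frac14-\frac\kappa x+\frac{\mu^2-1/4}{x^2}\Big)W
\]
which is asymptotic to $e^{-x/2}x^\kappa$ for $|\arg x|<3\pi/2$. We use the
classical formulas \cite[\S\S13.14--13.15]{DLMF}
\begin{equation}\label{eq:whit}
 W_\kappa=\sum_\pm\frac{\Gamma(\mp2\mu)}{\Gamma(\frac12\mp\mu-\kappa)}M_{\kappa,\pm\mu},
 \qquad W_{\kappa+1}=\Big(\frac x2-\kappa\Big)W_\kappa-xW_\kappa' .
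\end{equation}
Here $M_{\kappa,\mu}$ is the solution for which $x^{-1/2-\mu}M_{\kappa,\mu}(x)$ is
entire and equals $1$ at $0$. It satisfies
$M_{\kappa,\mu}(e^{i\pi}x)=e^{i\pi(1/2+\mu)}M_{-\kappa,\mu}(x)$.

\begin{lem}\label{lem:whit}
Let $\epsilon>0$. As $(1+|\kappa|)/x\to0$, one has uniformly
\begin{align*}
 W_\kappa(x)&\sim e^{\mathcal C(x,\kappa)}&&\text{if }|\arg x|\le\tfrac{3\pi}2-\epsilon,\\
 W_\kappa(e^{2i\pi}x)&\sim ie^{2i\pi\kappa}G(\kappa)e^{-\mathcal C(x,\kappa)}
 &&\text{if }|\arg x-\pi|\le\tfrac{3\pi}2-\epsilon .
\end{align*}
\end{lem}
\begin{proof}
We use the Liouville--Green theorem \cite[Chapter 6, Theorem 11.1]{O}. Along a
path to infinity on which $\Re\int q^{1/2}$ increases, the equation
$W''=(q+\tilde q)W$ has a solution $q^{-1/4}e^{-\int q^{1/2}}(1+\epsilon')$ with
$|\epsilon'|\le e^{\mathcal V}-1$, where
$\mathcal V=\int|q^{-1/4}(q^{-1/4})''-\tilde qq^{-1/2}|\,|\dd x|$.

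Take $q=\frac14-\frac\kappa x$. As a path, take a ray from $x$ with direction
$e^{i\vartheta}$, where $|\vartheta|\le\frac{\pi-\epsilon}2$ and
$|\vartheta-\arg x|\le\pi-\frac\epsilon2$. It stays at distance at least $c|x|$
from $0$, so it is admissible and $\mathcal V=O(1/|x|)$. The behaviour at infinity
identifies this solution with a multiple of $W_\kappa$, and the first formula
follows.

By \eqref{eq:whit} and the reflection formula for $\Gamma$, the coefficient of
$M_{-\kappa,\pm\mu}(x)$ in $W_\kappa(e^{3i\pi}x)$ is its coefficient in
$W_{-\kappa}(x)$ multiplied by
\[
 2e^{3i\pi(1/2\pm\mu)}\cos(\pi(\kappa\pm\mu))\,G(\kappa).
\]
For our values of $(\kappa,\mu)$, this equals $ie^{i\pi\kappa}G(\kappa)$ for both
signs. Hence
$W_\kappa(e^{2i\pi}x)=ie^{i\pi\kappa}G(\kappa)W_{-\kappa}(e^{-i\pi}x)$. The proof
of the first formula applies to $W_{-\kappa}$ and gives the second one.
\end{proof}

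Let $X=X_{\kappa/\alpha}$, with $\kappa/\alpha$ small. We choose
$\arg X=\frac\pi2+\arg(1-\tau)+\arg\frac X{i(1-\tau)}$, with principal values on
$\Diamond$. Then $X^{1/3}$ is a holomorphic coordinate on $\mathcal U$, and $r$
multiplies it by $\omega$.

\begin{prop}\label{prop:basis}
The holomorphic solutions of \eqref{eq:model} on $\mathcal U$ form a free module
over the holomorphic functions of $\tau$ on $\{|\tau-1|<2\delta\}$. A basis is
given by $X^{-\ell/6}W_\kappa(\alpha X)$ and $X^{-\ell/6}W_{\kappa+1}(\alpha X)$.
\end{prop}
\begin{proof}
A basis consists of the two functions $X^{n/3}$ with $n\in\{0,1,2\}$, $n\ne\ell$.
These are exactly $X^{1/2\pm\mu-\ell/6}$. Let $W^\pm$ be the two terms of
$W_\kappa$ in \eqref{eq:whit}; neither is zero. By the second formula in
\eqref{eq:whit}, the determinant of the proposed functions in this basis is a
non-zero multiple of the Wronskian of $W^+$ and $W^-$. It is therefore a non-zero
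constant.
\end{proof}

\section{Semiglobal estimate}\label{sec:semi}

Define
\begin{equation}\label{eq:Xi}
 \Xi=\Xi_{j,\kappa}(\alpha)=i\varepsilon_je^{i\pi\kappa}G(\kappa)\,
 \alpha^{-2\kappa}e^{-i\alpha J(\kappa/\alpha)} .
\end{equation}
For $\kappa\ge0$ this is
$\varepsilon_j\exp(i\pi(\kappa+\frac12)-iB_\kappa(\alpha))$. We argue along
sequences, whose index is omitted, under the following assumptions.

\begin{hyp}\label{hyp}
The class $j$ is fixed, and $(\alpha,\kappa)$ runs through a sequence such that
\begin{enumerate}
\item $|\alpha|\to\infty$, $\arg\alpha\to0$ and $\kappa/\alpha\to0$;
\item $\Xi^{-1}$ is bounded and $\Xi\,(1+\kappa)^2\alpha^{-2}\to0$.
\end{enumerate}
\end{hyp}

No rate is imposed on $\arg\alpha$ or on $\kappa/\alpha$. This is why the
conclusions will hold in a sector of fixed opening.

With $Z=(i\alpha)^\kappa e^{i\alpha J(\kappa/\alpha)/2}$, we normalise the local
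solutions as
\[
 g_1=(Z\Xi)^{-1}X^{-\ell/6}W_\kappa(\alpha X),\qquad
 g_2=(Z\alpha)^{-1}X^{-\ell/6}W_{\kappa+1}(\alpha X).
\]

\begin{defn}
Let $\mathcal E$ be the space of solutions of $P(\alpha)u=0$ on
$\C\setminus(\Lambda\pm\rho)$ which have the symmetries of $\mathcal H_j$ and
satisfy
\[
 \nu_0f/N=\mathsf c_1(\tau)g_1+\mathsf c_2(\tau)X^{-1}g_2\quad\text{on }\mathcal U,
\]
with $\mathsf c_1,\mathsf c_2$ holomorphic on $\{|\tau-1|<2\delta\}$. We set
$\res(u)=\mathsf c_2(1)$.
\end{defn}

By Proposition \ref{prop:basis} and the end of Section \ref{sec:ext}, the kernel
of $P(\alpha)$ in $\mathcal H_j$ is the kernel of $\res$ in $\mathcal E$.

\subsection{The conjugated problem}

Let $\mathcal O=\{|\tau-1|\ge\delta/2,\ |\tau+1|\ge\delta/2\}$ and
$H=H_{\kappa/\alpha}$. For $z\in\Diamond$ with $\tau=\tau(z)\in\mathcal O$, and
for $u\in\mathcal E$, set
\[
 E=\Big(\frac{1-\tau}{1+\tau}\Big)^\kappa e^{\alpha(\Psi(\tau)+H(\tau)-H(-\tau))},
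 \qquad M=(1-\tau^2)^{-\ell/6}E,\qquad Q=\frac f{NM},
\]
with principal branches. Division by $NM$ is our non-unitary conjugation. By
\eqref{eq:split}, these functions of $z$ continue across the four sides of
$\Diamond$, to regions containing thin sectors at the corners $0$ and $\lambda$.
Under Hypothesis \ref{hyp}, uniformly for $\tau\in\mathcal O$ with $|\tau|\ge1$,
\begin{equation}\label{eq:E}
 \log|E|=|\alpha|\big(\Re\Psi(\tau)+o(1)|\tau|^{-1/2}\big).
\end{equation}

Since $rz=\bar\varpi(\lambda-z)$, one has $f(rz)=\varpi^{-j}f(\lambda-z)$ and
$N(rz)=e^{\alpha\Omega}N(\lambda-z)$. Moreover
$E(\tau)E(-\tau)=e^{\alpha\Omega}$. Therefore
\begin{equation}\label{eq:star}
 (f/N)(rz)=\varpi^{-j}M(z)E(z)^{-2}Q(\lambda-z).
\end{equation}
For $z$ near the side $(0,\rho)$, the point $r^2z$ is near the side
$(\lambda,\rho)$, where $\arg(1-\tau)$ is smaller by $2\pi$. The congruence
imposed on $\kappa$ gives $M(r^2z)=-\omega^{-j}M(z)$ and $E(r^2z)^2=E(z)^2$. So
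\eqref{eq:three2}, and \eqref{eq:star} at the point $r^2z$, become
\begin{equation}\label{eq:glue}
\begin{aligned}
 \nu_0Q(z)&=\nu_2Q(r^2z)-(-1)^j\nu_1E(z)^{-2}Q(\lambda-z),\\
 Q(\varpi z)&=-(-1)^jE(z)^2Q(z).
\end{aligned}
\end{equation}

We now view $Q$ as a function of $\tau$ on the slit plane. Fix $\epsilon_1>0$ much
smaller than $\delta$ and $\epsilon_0$, and let
\[
 \mathcal S=\{\tau\in\mathcal O:\ |\tau|>1,\ 0\le-\Im\tau\le2\epsilon_1|\tau|\}.
\]
This set consists of two thin sectors below the slits. Let $F=Q$ on
$\mathcal O\setminus\mathcal S$. On $\mathcal S$, let $F$ be the continuation of
$Q$ from the upper half-plane. In the notation of \eqref{eq:glue}, this
continuation is $Q(r^2z)$ in the right sector and $Q(\lambda-z)$ in the left one.
Thus, for $\tau\in\mathcal S$,
\begin{equation}\label{eq:jump}
 \nu_0Q(\tau)=\begin{cases}
 \nu_2F(\tau)-(-1)^j\nu_1E(\tau)^{-2}F(-\tau)&\text{if }\Re\tau>0,\\
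 \nu_1F(\tau)-(-1)^j\nu_2E(-\tau)^2F(-\tau)&\text{if }\Re\tau<0,
 \end{cases}
\end{equation}
where the $\nu_k$ are evaluated at the corresponding point near $(0,\rho)$.

\subsection{The a priori estimate}

Let $\mathsf w=((1-\tau^2)/X_0)^{\ell/6}$, a non-vanishing holomorphic function on
$\{|\tau-1|<2\delta\}$.

\begin{prop}\label{prop:main}
Suppose Hypothesis \ref{hyp} holds. Far enough along the sequence, every non-zero
$u\in\mathcal E$ satisfies $F(0)\ne0$, so that $\dim\mathcal E\le1$. Moreover,
\[
 \mathsf w(1)\frac{\res(u)}{F(0)}=1-\Xi^{-1}+o(1).
\]
\end{prop}
\begin{proof}
It is enough to take non-zero elements $u\in\mathcal E$ along a subsequence and to
prove the claims along a further subsequence. We may assume that $\Xi^{-1}$
converges. Note that $F\not\equiv0$, since $f$ determines $u$.

\medskip\noindent\emph{Step 1: behaviour at $z=0$.}
Use the variable $t=|\alpha|^2/\tau(z)$, for which $T$ corresponds to $\Im t>0$.
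The functions
\[
 q=z^{-\ell}f(z),\qquad\tilde q=\tfrac12z^{-\ell}(u_1+u_2)(z,0)
\]
are holomorphic in $t$ for $|t|\le c|\alpha|^2$. One of them is even and the other
is odd. Extend the function $\mathfrak m$ of Proposition \ref{prop:WKB} from
$\Im t>0$ to $\Im t<0$ as an odd function, and put
$\hat q=\tilde q+\mathfrak mq$. Then $|q|$ and $|\hat q|$ are even, and on $T$ one
has $z^\ell\hat q=[u,y_1]/[y_0,y_1]$. By \eqref{eq:nu} and \eqref{eq:star}, for
small $z\in\overline T\setminus\{0\}$,
\begin{equation}\label{eq:qQ}
 |q|\asymp e^{\varphi}|Q(z)|,\qquad|\hat q|\asymp e^{-\varphi}|Q(\lambda-z)|,
 \qquad\varphi=\log|e^{\alpha\sigma}E|,
\end{equation}
with uniform constants. By Proposition \ref{prop:Psi} and \eqref{eq:E}, for bounded
$t$,
\begin{equation}\label{eq:phi}
 \varphi=c_1\Re\big((1-i)\sqrt t\big)+o(1).
\end{equation}
The main term is non-negative and invariant under $t\mapsto-\bar t$.

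By \eqref{eq:qQ} and \eqref{eq:jump}, $F$ is bounded for each fixed $\alpha$. We
normalise $u$ so that
\begin{equation}\label{eq:norm}
 \sup\{|F(\tau)|:\ |\tau-1|\ge\delta,\ |\tau+1|\ge\delta\}=1 .
\end{equation}

\medskip\noindent\emph{Step 2: matching with the local model.}
Let $\delta/2\le|\tau-1|\le\delta$ and $x=\alpha X$. Equation \eqref{eq:normal}
says that $e^{\mathcal C(x,\kappa)}=ZE$. By the definition of $F$ and by
\eqref{eq:star},
\[
 F(\tau)=\frac{g(z)}{\nu_0M(z)},\qquad
 F(-\tau)=\varpi^j\frac{E(z)^2g(rz)}{\nu_1M(z)} .
\]
In the first formula, $z$ is the preimage of $\tau$ prescribed by the definition
of $F$, and $-\pi\le\arg x\le3\pi/2-c$ for some $c>0$. In the second one,
$\lambda-z$ is the prescribed preimage of $-\tau$, and
$-\pi/2+c\le\arg x\le2\pi$. Lemma \ref{lem:whit} thus applies to both. One has
$e^{\mathcal C(x,\kappa+1)}\sim xe^{\mathcal C(x,\kappa)}$ and
$G(\kappa+1)/G(\kappa)=(\kappa+\frac12)^2-\mu^2$. With \eqref{eq:Xi} and
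Hypothesis \ref{hyp}, we obtain
\begin{equation}\label{eq:match}
 \begin{pmatrix}F(\tau)\\F(-\tau)\end{pmatrix}
 =\mathsf w(\tau)\left[\begin{pmatrix}\Xi^{-1}&1\\1&0\end{pmatrix}+o(1)\right]
 \begin{pmatrix}\mathsf c_1(\tau)\\\mathsf c_2(\tau)\end{pmatrix}.
\end{equation}
The matrix and its inverse are bounded. By the maximum principle, $\mathsf c_1$
and $\mathsf c_2$ are bounded in $\{|\tau-1|\le\delta\}$ by a constant times the
supremum of $|F|$ on the circles $|\tau\pm1|=\delta$. The same bound follows for
$F$ on the two annuli. In particular, $F$ is uniformly bounded on $\mathcal O$.

\medskip\noindent\emph{Step 3: $F$ converges to a constant.}
Let $\psi$ be a smooth function of $-\Im\tau/|\tau|$, equal to $0$ on
$[0,\epsilon_1]$ and to $1$ near $2\epsilon_1$. Define $F^\flat=F+\psi(Q-F)$ on
$\mathcal S$ and $F^\flat=F$ elsewhere. This function is smooth on $\mathcal O$.
Put $\eta=\min(1,|\tau|^{1/2}/|\alpha|)$.

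By \eqref{eq:E} and Proposition \ref{prop:Psi}, the factors $E(\tau)^{-2}$ and
$E(-\tau)^2$ in \eqref{eq:jump} are $O(e^{-c|\alpha||\tau|^{-1/2}})=O(\eta)$ on
the support of $\psi$. Here the exponential gain beats the loss caused by
$\arg\alpha$ and $\kappa$. With \eqref{eq:nu}, we obtain
\begin{equation}\label{eq:dbar}
 |F^\flat-F|+|\tau||\bar\partial F^\flat|\le C\eta\,(|F(\tau)|+|F(-\tau)|).
\end{equation}
Write $F^\flat=h+K$, where
\[
 K(\tau)=\frac1\pi\int_{\mathcal S}
 \frac{\tau\,\bar\partial F^\flat(\tau')}{\tau'(\tau-\tau')}\,\dd^2\tau'
\]
and $h$ is holomorphic. For $0<\gamma<1$, scaling gives
\begin{equation}\label{eq:kernel}
 \int_\C\frac{|\tau||\tau'|^{\gamma-2}}{|\tau-\tau'|}\,\dd^2\tau'=C_\gamma|\tau|^\gamma .
\end{equation}
Taking $\gamma=\frac12$, we get $|K|\le C|\tau|^{1/2}/|\alpha|$. So $h$ has a
removable singularity at infinity, and it is uniformly bounded by the maximum
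principle.

Along a subsequence, $h$, $\mathsf c_1$ and $\mathsf c_2$ converge locally
uniformly. On compact subsets of the interior of $\mathcal O$, $F$ has the same
limit as $h$. By \eqref{eq:match}, this limit extends holomorphically to the two
discs, so it is a constant $h_\infty$. Then \eqref{eq:match} gives
$\mathsf w\mathsf c_2=(1-\Xi^{-1})h_\infty+o(1)$. Since $F(0)\to h_\infty$, it
remains to prove that $h_\infty\ne0$.

\medskip\noindent\emph{Step 4: no concentration at $z=0$.}
Suppose that $h_\infty=0$. By Step 2, $F\to0$ uniformly on the closed annuli, so
$h\to0$ uniformly on $\mathcal O$. Thus $|F|\le o(1)+C\eta$. Insert this in
\eqref{eq:dbar}, and use \eqref{eq:kernel} with $\gamma=\frac12$ for the first
term and $\gamma=\frac34$ for the second. We find
\begin{equation}\label{eq:decay}
 |F|\le o(1)+C|t|^{-3/4}\qquad\text{uniformly for }|t|\ge1 .
\end{equation}
Fix $L\ge1$; below, $C$ does not depend on $L$. For $|t|\le L$, the factors
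$E(\tau)^{-2}$ and $E(-\tau)^2$ in \eqref{eq:jump} have modulus at most $1+o(1)$.
So $Q$ also satisfies \eqref{eq:decay} on $|t|=L$. By \eqref{eq:qQ},
\eqref{eq:phi} and parity, on this circle $q$ is bounded and
\begin{equation}\label{eq:circle}
 |\hat q(t)|\le CL^{-3/4}+o(1),\qquad|\hat q(t)q(\bar t)|\le CL^{-3/2}+o(1).
\end{equation}

The jump $\mathsf W(t)=\mathfrak m(t+i0)-\mathfrak m(t-i0)$ is even. Since
$\mathcal Ry_1=-y_2$, the function $\mathfrak m$ describes the direction of
$y_2(z,0)$ when $\Im t<0$. Hence, for $t>0$,
\[
 \mathsf W=\frac{[y_1,y_2]}{[y_0,y_1][y_0,y_2]}=\frac{i\nu_0}{2\nu_1\nu_2N^2}.
\]
By Proposition \ref{prop:WKB}, $\arg\mathsf W\to\pi/2$ uniformly on $[-L,L]$, and
$|\mathsf W|\ge c$ on $[-1,1]$. Cauchy's theorem in the two half-discs gives
\[
 \int_{-L}^L\mathsf W(t)|q(t)|^2\,\dd t=-\oint_{|t|=L}\hat q(t)\overline{q(\bar t)}\,\dd t .
\]
Taking imaginary parts and using \eqref{eq:circle}, we obtain
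$\limsup\int_{-1}^1|q|^2\le CL^{-1/2}$. As $L$ is arbitrary and the functions $q$
form a normal family, $q\to0$ locally uniformly in $t\in\C$.

Since $\mathfrak m$ is bounded, \eqref{eq:circle} now gives
$|\tilde q|\le CL^{-3/4}+o(1)$ on $|t|=L$, hence inside. So $\tilde q$ and
$\hat q$ also tend to $0$ locally uniformly. By \eqref{eq:qQ} and
\eqref{eq:jump}, $F\to0$ uniformly on every set $\{|t|\le L\}$. With
\eqref{eq:decay}, this contradicts \eqref{eq:norm}.
\end{proof}

\section{Global results}\label{sec:global}

We first pass from the estimate to the existence of magic parameters.

\begin{prop}\label{prop:char}
Fix $j$. Consider a sequence of values of $\kappa$ and of open discs on which
Hypothesis \ref{hyp} holds uniformly in $\alpha$. Far enough along the sequence,
there is a holomorphic function $\Delta=1-\Xi^{-1}+o(1)$ on the disc with the
following property. The kernel of $P(\alpha)$ in $\mathcal H_j$ has dimension $1$
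if $\Delta(\alpha)=0$, and is trivial otherwise.
\end{prop}
\begin{proof}
By the end of Section \ref{sec:ext}, the function $g=X^{-1}g_2$ corresponds to a
solution on $\mathcal U\setminus\{\rho\}$ with $\mathcal Tu=\omega^ju$. Multiply it
by a radial cut-off equal to $1$ near $\rho$. The stabiliser of $\rho$ in the
group generated by $\Lambda$ and $z\mapsto\varpi z$ is generated by $r$. So the
product extends to a function $v_\alpha$ with the symmetries of $\mathcal H_j$.

Computed off $\Lambda\pm\rho$, $P(\alpha)v_\alpha$ is a smooth element
$\tilde v_\alpha$ of $\mathcal H_{j+1}$. By Lemma \ref{lem:fred},
\[
 u_\alpha=v_\alpha-P(\alpha)^{-1}\tilde v_\alpha
\]
is meromorphic in $\alpha$. Away from its poles, $u_\alpha\in\mathcal E$ and
$\res(u_\alpha)=1$. Let $\Delta=\mathsf w(1)/F(0)$, where $F$ is computed from
$u_\alpha$. By Proposition \ref{prop:main}, $\Delta=1-\Xi^{-1}+o(1)$ uniformly. In
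particular $\Delta$ is bounded, hence holomorphic.

If $\Delta(\alpha_0)=0$, then $u_\alpha$ has a pole at $\alpha_0$, and
$P(\alpha_0)$ has a kernel in $\mathcal H_j$. Conversely, if this kernel is
non-trivial, it equals $\mathcal E$ and has dimension $1$. Then no element of
$\mathcal E$ has residue $1$, so $u_\alpha$ has a pole at $\alpha_0$. The leading
Laurent coefficient lies in the kernel and thus has $F(0)\ne0$. Therefore
$\Delta(\alpha_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BS}]
For $\kappa\in\frac12\Z$ with $\kappa\ge-\frac12$, let $b_\kappa(\alpha)$ be the
logarithm of the modulus of \eqref{eq:Xi}. Thus $b_\kappa=\Im B_\kappa$ for
$\kappa\ge0$, and $b_0=\Theta\Im\alpha$. By Stirling's formula, for $\kappa/\alpha$
small,
\begin{equation}\label{eq:step}
 b_{\kappa+1/2}-b_\kappa=-\log\frac{|\alpha|}{1+\kappa}+O(1).
\end{equation}
So the second part of Hypothesis \ref{hyp} means that $b_\kappa$ is bounded from
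below and $b_{\kappa+1}\to-\infty$.

For the first two claims, it suffices to consider a sequence with $n\to\infty$ and
$m/n\to0$. On the disc $\{|\alpha-\beta_{m,n}|<1/\Theta\}$, one has
$\arg\alpha\to0$ and $b_{m/2}=O(1)$.

If $\ell\equiv m+1$ modulo $2$, we apply Proposition \ref{prop:char} with
$\kappa=m/2$. It gives
\[
 \Delta=1-(-1)^n\varepsilon_je^{i\Theta(\alpha-\beta_{m,n})}+o(1).
\]
By Rouch\'e's theorem, if $\varepsilon_j=(-1)^n$ then $\Delta$ has exactly one
zero, at distance $o(1)$ from $\beta_{m,n}$. Otherwise it has none.

If $\ell\equiv m$ modulo $2$, we take $\kappa=(m-1)/2$. By \eqref{eq:step},
$b_\kappa\to+\infty$ and $b_{\kappa+1}\to-\infty$. So $\Delta\to1$, and there is no
zero.

Thus, for even $m$, exactly one class $j\in\{1,4\}$ contributes one parameter. For
odd $m$, the two classes of one of the pairs $\{0,2\}$, $\{3,5\}$ contribute one
parameter each, and these coincide by Lemma \ref{lem:fred}. The discs are
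disjoint: for different $m$ this follows from \eqref{eq:step}, and for equal $m$
from $B_\kappa'\to\Theta$.

For the third claim, consider a sequence of magic parameters with
$|\alpha|\to\infty$ and $0\le\arg\alpha\to0$, with kernel in a fixed
$\mathcal H_j$. Since $0\le b_0=o(|\alpha|)$, \eqref{eq:step} provides
$\kappa'\ge-\frac12$ with $2\kappa'\equiv\ell-1$, $\kappa'=o(|\alpha|)$ and
$b_{\kappa'}\ge0>b_{\kappa'+1}$. Along a subsequence, either
$b_{\kappa'+1}\to-\infty$ and we take $\kappa=\kappa'$, or $b_{\kappa'+1}$ is
bounded and we take $\kappa=\kappa'+1$. Hypothesis \ref{hyp} holds in both cases.

Proposition \ref{prop:main}, applied to an element of the kernel, gives $\Xi\to1$.
As $b_{-1/2}\to+\infty$, this forces $\kappa\ge0$. So
$B_\kappa(\alpha)=\pi(n+\kappa+\frac12)+o(1)$ for some integers
$n\sim\Theta|\alpha|/\pi$. Hence $\kappa/n\to0$ and $\alpha-\beta_{2\kappa,n}\to0$,
and eventually $\alpha=\alpha_{2\kappa,n}$.
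\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
For real $\kappa\ge0$ with $\kappa/\alpha$ small, let
\[
 \mathcal F(\alpha,\kappa)=\alpha J(\kappa/\alpha)+2i\kappa(\log\kappa-\log\alpha-1).
\]
This function is homogeneous of degree $1$, and
\begin{equation}\label{eq:F}
 B_\kappa=\mathcal F+O(1),\qquad\partial_\alpha\mathcal F=\Theta+O(\kappa/\alpha),\qquad
 \partial_\kappa\mathcal F=-2i\log(|\alpha|/\kappa)+O(1).
\end{equation}
Reduce $\theta_1$ if necessary. For $0\le\arg\alpha\le\theta_1$ there is then a
unique $I_1\ge0$, small relative to $|\alpha|$, such that $\mathcal F(\alpha,I_1)$
is real. Let $I_2=\mathcal F(\alpha,I_1)/\pi$.

By \eqref{eq:F}, the \emph{action map} $I=(I_1,I_2)$ is homogeneous of degree $1$,
Lipschitz and injective on this sector, and analytic in its interior. Its Jacobian
at $e^{i\vartheta}$ has modulus $d(\vartheta)/3$, where
\begin{equation}\label{eq:density}
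 d(\vartheta)=\frac3\pi\,
 \frac{|\partial_\alpha\mathcal F|^2}{|\Im\partial_\kappa\mathcal F|}
 \big(e^{i\vartheta},I_1(e^{i\vartheta})\big)>0 .
\end{equation}
As $\vartheta\to0$, the equation for $I_1$ gives
$2I_1\log(1/I_1)\sim\Theta\vartheta$. Hence $\log I_1\sim\log\vartheta$, and the
asymptotic formula for $d$ follows.

The parameters $\alpha_{0,n}$ are real, by uniqueness and symmetry. The others lie
in the upper half-plane, by \eqref{eq:step}. For $m/n$ small, \eqref{eq:F} gives
\[
 I(\alpha_{m,n})=\Big(\frac m2,\ n+\frac{m+1}2\Big)+O(1).
\]
Weighted by $1$ for even $m$ and by $2$ for odd $m$, the lattice on the right has
density $3$.

Let $\theta_0$ be small enough in terms of $c_0$ and $\theta_1$, let
$\theta\le\theta_0$, and let $S=\{|\alpha|\le1,\ 0\le\arg\alpha\le\theta\}$. By
Theorem \ref{thm:BS}, the number of magic parameters in $RS$ equals the weighted
number of lattice points in $R\,I(S)$, up to points at bounded distance from the
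boundary. That boundary is rectifiable, so this number is
\[
 3R^2\operatorname{Area}I(S)+O(R)=\frac{R^2}2\int_0^\theta d(\vartheta)\,\dd\vartheta+O(R).
\]
Complex conjugation gives the formula for $\mathcal N_\theta$, and the lower bound
on $\mathcal N$ follows.

The upper bound is standard. The reciprocals of the magic parameters are
eigenvalues of $P(0)^{-1}A$, whose $n$-th singular value is $O(n^{-1/2})$. By
Weyl's inequality, its $n$-th eigenvalue is $O((n!)^{-1/(2n)})=O(n^{-1/2})$.
\end{proof}

\section{A numerical comparison}

The computations of this section are not certified, and they are not used in the
proofs. Expanding \eqref{eq:add} in $s=\sqrt2z^{3/2}$ gives
\[
 \tfrac13\sigma(z)\approx0.8740\,s-0.2749\,s^2+0.0447\,s^3 .
\]
Numerical integration of \eqref{eq:Psi} then yields $\Theta\approx2.075$. The row
$m=0$ allows a comparison with published values, since
$\beta_{0,n}=\pi(n+\frac12)/\Theta$. We find $\beta_{0,6}\approx9.84$ and
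$\beta_{0,7}\approx11.36$, while \cite{TKV} reports magic parameters at $9.829$ and
$11.345$.

\begin{thebibliography}{99}
\bibitem{BEWZ} S.~Becker, M.~Embree, J.~Wittsten, and M.~Zworski. Mathematics of
magic angles in a model of twisted bilayer graphene. \emph{Probab. Math. Phys.},
3(1), 2022.
\bibitem{BHZ1} S.~Becker, T.~Humbert, and M.~Zworski. Integrability in the chiral
model of magic angles. \emph{Comm. Math. Phys.}, 403, 2023.
\bibitem{BHZ2} S.~Becker, T.~Humbert, and M.~Zworski. Fine structure of flat bands
in a chiral model of magic angles. arXiv:2208.01628.
\bibitem{BHZ3} S.~Becker, T.~Humbert, and M.~Zworski. Degenerate flat bands in
twisted bilayer graphene. arXiv:2306.02909.
\bibitem{BL} M.~Bertola and S.~Y. Lee. First colonization of a spectral outpost in
random matrix theory. \emph{Constr. Approx.}, 30, 2009.
\bibitem{BM} R.~Bistritzer and A.~H. MacDonald. Moir\'e bands in twisted
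double-layer graphene. \emph{Proc. Natl. Acad. Sci. USA}, 108, 2011.
\bibitem{DZ} P.~Deift and X.~Zhou. A steepest descent method for oscillatory
Riemann--Hilbert problems. \emph{Ann. of Math.}, 137, 1993.
\bibitem{DL} A.~Deleporte and Y.~Le~Floch. Regular Bohr--Sommerfeld rules for
non-self-adjoint Berezin--Toeplitz operators and complex Lagrangian states.
arXiv:2504.00965.
\bibitem{DZZ} S.~Dyatlov, H.~Zeng, and M.~Zworski. WKB structure in a scalar model
of flat bands. arXiv:2508.18021.
\bibitem{KM} T.~Kriecherbauer and K.~T.-R. McLaughlin. Strong asymptotics of
polynomials orthogonal with respect to Freud weights. \emph{Int. Math. Res. Not.},
1999.
\bibitem{MS} A.~Melin and J.~Sj\"ostrand. Bohr--Sommerfeld quantization condition
for non-selfadjoint operators in dimension 2. \emph{Ast\'erisque}, 284, 2003.
\bibitem{O} F.~W.~J. Olver. \emph{Asymptotics and Special Functions}. Academic
Press, 1974.
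\bibitem{DLMF} F.~W.~J. Olver, D.~W. Lozier, R.~F. Boisvert, and C.~W. Clark,
editors. \emph{NIST Handbook of Mathematical Functions}. Cambridge University
Press, 2010.
\bibitem{RGMN} Y.~Ren, Q.~Gao, A.~H. MacDonald, and Q.~Niu. WKB estimate of bilayer
graphene's magic twist angles. \emph{Phys. Rev. Lett.}, 126, 2021.
\bibitem{S} Y.~Sibuya. \emph{Global Theory of a Second Order Linear Ordinary
Differential Equation with a Polynomial Coefficient}. North-Holland, 1975.
\bibitem{TKV} G.~Tarnopolsky, A.~J. Kruchkov, and A.~Vishwanath. Origin of magic
angles in twisted bilayer graphene. \emph{Phys. Rev. Lett.}, 122:106405, 2019.
\bibitem{WL} A.~B. Watson and M.~Luskin. Existence of the first magic angle for the
chiral model of bilayer graphene. \emph{J. Math. Phys.}, 62, 2021.
\bibitem{Zeng} H.~Zeng. Trace formulas for TBG. arXiv:2609.13080.
\bibitem{Z} M.~Zworski. Mathematical results on the chiral models of twisted
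bilayer graphene (with an appendix by M.~Yang and Z.~Tao). \emph{J. Spectr.
Theory}, 14:1063--1107, 2024.
\end{thebibliography}
\end{document}
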